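\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\bd}{\mathbf d}\newcommand{\bm}{\mathbf m}\newcommand{\by}{\mathbf y}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
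\newcommand{\fa}{\mathfrak a}\newcommand{\h}{\mathfrak h}
\newcommand{\la}{\lambda}\newcommand{\si}{\sigma}\newcommand{\eps}{\epsilon}
\newcommand{\De}{\Delta}\newcommand{\ga}{\gamma}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\pr}{par}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Positivity of edge-weighted hook sums over arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hook summation formulas for increasing trees are tied to the multilinear
coefficient of a logarithm, and they explain why that coefficient is positive.
We study the whole logarithm. Each vertex of a directed graph now carries a
Young diagram, and each edge carries a weighted product of $(q,t)$-hook factors,
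in the numerator or in the denominator. We prove that, for every graph, each
coefficient of the normalized plethystic logarithm of the resulting sum is a
character of $GL_2$, up to an explicit sign. It follows that the Kac polynomials
of every quiver are specializations of two-variable polynomials with nonnegative
coefficients, and that the refined invariants defined by Nekrasov's partition
function have the predicted signs. The proof filters local cohomology modules on
Hilbert schemes of points until they become free.
\end{abstract}

\noindent\textbf{Keywords:} hook formula, increasing tree, plethystic logarithm,
Kac polynomial, Hilbert scheme.

\section{Introduction}

\subsection{Background}

Let $\cU_r$ be the set of unordered increasing trees on $[r]=\{1,\dots,r\}$. In
such a tree $T$, every vertex $v\ne1$ has a father $f_T(v)<v$, and the
\emph{hook} $\h_T(v)$ consists of $v$ and its descendants. F\'eray, Goulden and
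Lascoux \cite{FGL}, extending \cite{FG}, proved the edge-weighted hook formula
\begin{equation}\label{eq:FGL}
\sum_{T\in\cU_r}\prod_{v=2}^r\Big(x_{f_T(v)}\sum_{w\in\h_T(v)}y_{v,w}\Big)
=x_1y_{r,r}\prod_{i=2}^{r-1}\Big(\sum_{j\le i}x_jy_{i,i}+\sum_{j>i}x_iy_{i,j}\Big).
\end{equation}
For $y_{v,w}=x_w$ the right side counts Cayley trees by degrees. They asked for a
proof of \eqref{eq:FGL} through Cayley trees, and Carrell \cite{Carrell} gave one.

One reason that hook sums count Cayley trees is that they are logarithms. For
indeterminates $p_{ij}$, $i<j$, we have
\begin{equation}\label{eq:treelog}
[X_1\cdots X_r]\,\log\sum_{S\subseteq[r]}\ \prod_{i\in S}X_i\prod_{\substack{i,j\in S\\ i<j}}p_{ij}
=\sum_{T\in\cU_r}\prod_{v=2}^r\Big(\prod_{w\in\h_T(v)}p_{f_T(v),w}-1\Big).
\end{equation}
Indeed, both sides count connected graphs on $[r]$ with weight $p_{ij}-1$ on the
edge $ij$. On the left this is the exponential formula. On the right, one deletes
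the smallest vertex and repeats the process in each remaining component (see
\cite{Gessel,Dolega}). If $p_{ij}=1+x_ix_j$, the terms of lowest degree in
\eqref{eq:treelog} give the case $y_{v,w}=x_w$ of \eqref{eq:FGL}. If each
$p_{ij}$ is a nonnegative power of $q$, the right side is $(q-1)^{r-1}$ times a
polynomial with nonnegative coefficients. So the hook sum reveals a positivity
that the logarithm conceals.

This polynomial is one coefficient of a much larger logarithm, in which each
vertex carries a Young diagram in place of a single box. Consider a directed
graph (a \emph{quiver}) on $[r]$, with loops and multiple edges allowed. Its
\emph{Kac polynomial} $A_\bd(q)$ counts the absolutely indecomposable
representations of dimension $\bd\in\N^r$ over $\mathbb F_q$. Hua's formula
\cite[Theorem 4.9]{Hua} states that
\begin{equation}\label{eq:Hua}
\sum_{\bd\ne0}A_\bd(q)X^\bd=(q-1)\Log\sum_{\la^1,\dots,\la^r}\ \prod_{i=1}^r
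\frac{X_i^{|\la^i|}}{q^{\langle\la^i,\la^i\rangle}b_{\la^i}(q^{-1})}
\prod_{e:i\to j}q^{\langle\la^i,\la^j\rangle}.
\end{equation}
Here the $\la^i$ are partitions, $\langle\la,\mu\rangle=\sum_k\la_k\mu_k$, and
$b_\la(z)=\prod_k\prod_{j=1}^{\la_k-\la_{k+1}}(1-z^j)$. The operation $\Log$ is
inverse to $\Exp f=\exp\sum_{k\ge1}f^{(k)}/k$, where $f^{(k)}$ is obtained from
$f$ by raising every variable to the power $k$. For $\bd=(1,\dots,1)$,
\eqref{eq:Hua} reduces to \eqref{eq:treelog}; see also \cite{AMRV}. For general
$\bd$, nonnegativity of the coefficients was Kac's conjecture \cite{Kac}. It was
proved for indivisible $\bd$ by Crawley-Boevey and Van den Bergh \cite{CBVdB},
for quivers with a loop at each vertex by Mozgovoy \cite{Mozgovoy}, and in
general by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV13}.

Hua's series is in turn a limit of a hook sum with two parameters $q,t$ and a
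weight on each edge. Sums of this kind were introduced in gauge theory by
Nekrasov \cite{Nekrasov}, where their logarithms are expected to count states
\cite{HIV,IKV}. The case of one vertex with loops arose in the work of Hausel and
Rodriguez-Villegas on character varieties \cite{HRV,HLRV11}, and in that case
Mellit \cite{Mellit} proved that the logarithm has polynomial coefficients. In
this paper we determine the signs of all coefficients, for all graphs.

\subsection{The main result}

For a partition $\la$ and any cell $s=(i,j)$, inside $\la$ or not, put
$a_\la(s)=\la_i-j$ and $l_\la(s)=\la'_j-i$. Define
$\delta_\la=\prod_{s\in\la}q^{a_\la(s)}t^{l_\la(s)}$ and the hook product
\begin{equation}\label{eq:hook}
n_{\la\mu}(u)=\prod_{s\in\la}\big(1-u\,q^{a_\mu(s)+1}t^{-l_\la(s)}\big)
\prod_{s\in\mu}\big(1-u\,q^{-a_\la(s)}t^{l_\mu(s)+1}\big).
\end{equation}
Fix a directed graph on $[r]$ with a finite edge set $E$. Give each vertex an
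integer $k_i$, and give each edge a sign $\eps_e=\pm1$ and an indeterminate
weight $u_e$. The \emph{hook sum} of the graph is
\begin{equation}\label{eq:Z}
Z=\sum_{\la^1,\dots,\la^r}\ \prod_{i=1}^r
\frac{\big((-1)^{|\la^i|}\delta_{\la^i}\big)^{k_i}X_i^{|\la^i|}}{n_{\la^i\la^i}(1)}
\ \prod_{e:i\to j}n_{\la^i\la^j}(u_e)^{\eps_e},
\end{equation}
a power series in the $X_i$ and $u_e$ over $\Q(q,t)$. For $\bd\in\N^r$ and
$\bm\in\N^E$, define $L_{\bd,\bm}$ and a parity by
\[
(q-1)(1-t)\Log Z=\sum_{\bd,\bm}L_{\bd,\bm}(q,t)\,X^\bd u^\bm,\qquad
\pr(\bd,\bm)=\sum_{i=1}^r(k_i+1)d_i+\sum_{e:\,\eps_e=1}m_e .
\]

\begin{theorem}\label{thm:main}
For every graph, all choices of $k_i$ and $\eps_e$, and all $\bd,\bm$, the
rational function $(-1)^{\pr(\bd,\bm)}L_{\bd,\bm}(q,t)$ is a Laurent polynomial
with nonnegative integer coefficients. More precisely, it is a character of
$GL_2$, that is, a finite sum of terms
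\[
(qt)^a\,(q^b+q^{b-1}t+\dots+t^b),\qquad a\in\Z,\quad b\ge0 .
\]
\end{theorem}

We give three specializations. The first returns to trees. For a single box we
have $n_{\square\emptyset}(u)=1-u$, $n_{\emptyset\square}(u)=1-qtu$ and
$n_{\square\square}(u)=(1-qu)(1-tu)$. Suppose that there are no loops, and let
$p_{ij}$ be the product of
$\big(n_{\square\square}/n_{\square\emptyset}n_{\emptyset\square}\big)(u_e)^{\eps_e}$
over the edges between $i$ and $j$. By \eqref{eq:treelog}, the coefficient of
$X_1\cdots X_r$ in $(q-1)(1-t)\Log Z$ is
\[
(-1)^{1+\sum k_i}\prod_{e}\big((1-u_e)(1-qtu_e)\big)^{\eps_e}
\sum_{T\in\cU_r}\prod_{v=2}^r\frac{\prod_{w\in\h_T(v)}p_{f_T(v),w}-1}{(1-q)(1-t)} .
\]
At $q=t=1$ the factor for $v$ becomes $\sum_{w\in\h_T(v)}y_{f_T(v),w}$, where
$y_{ij}=\sum_e\eps_eu_e/(1-u_e)^2$ is summed over the same edges. Thus the
multilinear coefficient deforms the edge-weighted hook sum that counts Cayley
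trees.

The second specialization concerns quivers. Let $o_i$ be the outdegree of $i$,
and take $\eps_e=1$ and $k_i=o_i-1$ throughout. Let $K_\bd(z,w)$ be the
coefficient of $X^\bd$ in $(q-1)(1-t)\Log Z$ after the substitution
\[
q=z^2,\qquad t=w^2,\qquad u_e=(zw)^{-1},\qquad X_i\mapsto(zw)^{o_i}X_i .
\]

\begin{corollary}\label{cor:kac}
For every quiver and every $\bd\ne0$, $K_\bd(-z,w)$ is a symmetric polynomial in
$z,w$ with nonnegative integer coefficients, and $K_\bd(z,0)=A_\bd(z^2)$.
\end{corollary}

\begin{proof}
Only finitely many $\bm$ contribute to $K_\bd$. The term $L_{\bd,\bm}$ is
multiplied by $(zw)^{\sum o_id_i-\sum m_e}$, and this exponent is congruent to
$\pr(\bd,\bm)$ modulo $2$. By Theorem~\ref{thm:main}, $K_\bd(-z,w)$ is therefore
a symmetric Laurent polynomial with nonnegative integer coefficients.

We can distribute the factors of \eqref{eq:Z} so that a vertex with diagram $\la$
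contributes $\prod_{s\in\la}(q^{a_\la(s)+1}-t^{l_\la(s)})^{-1}(q^{a_\la(s)}-t^{l_\la(s)+1})^{-1}$
and an edge from $\la$ to $\mu$ contributes
$(-zw)^{|\la|}\delta_\la\,n_{\la\mu}(1/zw)$. Both are regular at $w=0$. There the
first equals $q^{-\langle\la,\la\rangle}/b_\la(q^{-1})$, and the second equals
$\prod_{s\in\la}q^{a_\la(s)+a_\mu(s)+1}=q^{\langle\la,\mu\rangle}$. So $K_\bd$ has
no negative powers of $w$, hence none of $z$, and \eqref{eq:Hua} gives its value
at $w=0$.
\end{proof}

For example, two parallel edges give $K_{(1,1)}=(z-w)^2+(1-zw)^2$, which refines
$A_{(1,1)}=q+1$. The positivity of $A_\bd$ is just the case $w=0$ of the
corollary, and our proof does not use it. For one vertex with $g$ loops, $K_\bd$
is the function of \cite{HRV}, and we obtain the signs predicted there. (Its
value at $w=0$ was recently interpreted geometrically in \cite{SV}.)

The third specialization is Nekrasov's partition function of rank $r$,
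\[
Z_r=\sum_{\la^1,\dots,\la^r}X^{|\la^1|+\dots+|\la^r|}\prod_{i,j=1}^r n_{\la^i\la^j}(c_j/c_i)^{-1},
\]
expanded as a power series in $X$ and the ratios $\kappa_i=c_{i+1}/c_i$.

\begin{corollary}\label{cor:nek}
The coefficient of any monomial $X^n\kappa^{\mathbf a}$ in
$(-1)^{rn}(q-1)(1-t)\Log Z_r$ is a character of $GL_2$.
\end{corollary}

\begin{proof}
Formula \eqref{eq:char} below gives
$n_{\mu\la}(u^{-1})=(-u)^{-|\la|-|\mu|}(qt)^{|\la|}\delta_\la\delta_\mu^{-1}\,n_{\la\mu}(u/qt)$.
Apply this to the factors with $i>j$. Then $Z_r$ becomes a specialization of
\eqref{eq:Z} with $k_i=2i-r-1$, and with two edges $i\to j$ of sign $-1$ for each
$i<j$. Their weights are $c_j/c_i$ and $c_j/(qt\,c_i)$, and each $X_i$ is $X$
times a monomial in $qt$ and the $\kappa$'s. Finally,
$\pr(\bd,\bm)\equiv r\sum d_i\pmod 2$.
\end{proof}

For $r=2$ these coefficients are the refined Gopakumar--Vafa invariants that
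\cite{IKV} attaches to local $\mathbb P^1\times\mathbb P^1$. The physical
prediction involves two copies of $SL_2$. We obtain the signs, and the copy that
acts on $q/t$; we make no claim about the other copy.

\subsection{Outline of paper}

In Section 2 we write $Z$ as the character of a family of modules indexed by
finite sets, and we show that the logarithm is positive for families that we call
\emph{free}. In Section 3 we filter our family repeatedly, without changing its
character, until it is free.

Several ingredients are borrowed. We use Haiman's theorem on the isospectral
Hilbert scheme \cite{Haiman}, and the bundles on the edges are those of
\cite{NY,CO}. Factorization is a known way to control the poles of a logarithm
\cite{Okounkov}, and Efimov \cite{Efimov} deduced positivity in one variable from
freeness. The key inclusion \eqref{eq:key} is modelled on the minimal extension
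of perverse coherent sheaves \cite{AB}, although we do not use that theory. The
main difficulty is that the bundle on an edge between different vertices does not
factorize equivariantly; this is overcome in Section 3.2.

Our proof produces a vector space for each $L_{\bd,\bm}$, but no basis. It
remains an open problem to find objects, extending the trees of
\eqref{eq:treelog}, that $L_{\bd,\bm}$ counts.

\section{A family of modules}

\subsection{Systems}

A \emph{coloured set} is a finite nonempty set $B$ with a map to $[r]$. Its
\emph{type} $\bd$ lists the sizes of the colour classes. Bijections are required
to preserve colours, and $S_B$ is the group of bijections from $B$ to itself. Let
$R_B=\C[x_b,y_b:b\in B]$, let $\bar x_B$ and $\bar y_B$ be the averages of the
$x_b$ and of the $y_b$, and let $J_B$ be the ideal generated by all $x_b-x_{b'}$.

For set partitions of $B$, we write $\si\le\pi$ if $\si$ refines $\pi$. We write
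$\hat1$ for the partition with one block, and $\si|C$ for the partition induced
on a subset $C$. Put
\[
\De_\pi=\prod(x_b-x_{b'}),
\]
where $(b,b')$ runs over the ordered pairs of elements in different blocks of $\pi$.

Let $\fa$ be the Lie algebra of vector fields on $\C^2$ spanned by
\[
\partial_x,\qquad\partial_y,\qquad\theta=y\partial_x,\qquad x\partial_y,\qquad
\eta=x\partial_x-y\partial_y .
\]
It acts diagonally on $R_B$; for instance $\theta(x_b)=y_b$. We give $x$ and $y$
the bidegrees $(1,0)$ and $(0,1)$, so these five fields also have bidegrees.

\begin{definition}\label{def:module}
A \emph{$B$-module} is a direct sum $N=\bigoplus_{\bm\in\N^E}N^\bm$ of bigraded
$R_B$-modules $N^\bm=\bigoplus_{i,j}N^\bm_{i,j}$, each with a bigraded action of
$\fa$, such that:
\begin{itemize}
\item[(a)] $[\xi,g]=\xi(g)$ for $\xi\in\fa$ and $g\in R_B$, and $\eta$ acts on
$N^\bm_{i,j}$ as $i-j$;
\item[(b)] each $\bigoplus_iN^\bm_{i,j}$ is finitely generated over
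$\C[x_b:b\in B]$, and for fixed $\bm$ it is zero when $j$ is large.
\end{itemize}
We give $N^\bm$ the parity $\pr(\bd,\bm)$, where $\bd$ is the type of $B$, and put
\[
\ch N=\sum_{\bm,i,j}(-1)^{\pr(\bd,\bm)}\dim N^\bm_{i,j}\;q^it^ju^\bm .
\]
\end{definition}

The coefficient of $u^\bm$ lies in the field $\Q((q))((t^{-1}))$, which contains
$\Q(q,t)$. If a $C$-module $N_C$ is given for each block $C$ of $\pi$, then
$N_\pi=\bigotimes_{C\in\pi}N_C$ is a $B$-module. Such tensor products are taken
over $\C$, with the usual sign rule for exchanging odd factors.

We adopt one convention throughout. \emph{Whenever an exponent is asserted to
exist, it may depend on the degree $\bm$, but not on the element of that degree.}
This is harmless in tensor products, since $\bm$ has only finitely many
decompositions.

\begin{lemma}\label{lem:weyl}
\emph{(a)} Let $N$ be a $B$-module and $\bar N=\ker\partial_x\cap\ker\bar y_B$.
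Then $N=\bar N\otimes\C[\bar x_B,\partial_y]$, so
$(q-1)(1-t)\ch N=t\ch\bar N$. Moreover, $\mathfrak{sl}_2$ acts canonically on
$\bar N$, preserving $\bm$ and $i+j$, with weight $i-j-1$ on $\bar N^\bm_{i,j}$.

\emph{(b)} If $C,D$ are different blocks of $\pi$, then $\bar y_C-\bar y_D$ is
surjective on $N_\pi$. The polynomial $\De_\pi$ is injective on $N_\pi$, and on
its quotient by any submodule that is stable under the action of $\fa$ on each
factor separately.
\end{lemma}

\begin{proof}
If two operators on a vector space satisfy $[P,P']=\pm1$ and $P$ is locally
nilpotent, then the space is $\ker P\otimes\C[P']$. In particular $P$ is
surjective and $P'$ is injective. By Definition~\ref{def:module}(b), $\partial_x$
and the $y_b$ are locally nilpotent.

For (a), use the commuting pairs $(\partial_x,\bar x_B)$ and
$(\bar y_B,\partial_y)$. The operators $\theta-\bar y_B\partial_x$,
$x\partial_y-\bar x_B\partial_y$ and $\eta-\bar x_B\partial_x+\bar y_B\partial_y$
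commute with both pairs and satisfy the relations of $\mathfrak{sl}_2$. On
$\bar N$ the last one equals $\eta-1$.

For (b), let $\partial^C_x,\partial^C_y$ act on the factor $N_C$ only. Use the
pair $(\bar y_C-\bar y_D,\partial_y^C)$, and the pairs
$(\partial_x^C,x_b-x_{b'})$ with $b\in C$ and $b'\notin C$.
\end{proof}

In particular $N_\pi$ is a submodule of $N_\pi[\De_\pi^{-1}]$, on which $\fa$
acts by the quotient rule.

\begin{definition}\label{def:system}
A \emph{presystem} consists of a $B$-module $N_B$ for each coloured set $B$, and
a graded $R_B$-linear map $\phi_\pi:N_B\to N_\pi[\De_\pi^{-1}]$ for each
partition $\pi$ of $B$. These are functorial in bijections, $\phi_{\hat1}$ is the
identity, and:
\begin{itemize}
\item[(S1)] if $\si\le\pi$, then $\phi_\si=\phi^\pi_\si\circ\phi_\pi$, where
$\phi^\pi_\si:N_\pi[\De_\pi^{-1}]\to N_\si[\De_\si^{-1}]$ is induced by
$\bigotimes_{C\in\pi}\phi_{\si|C}$;
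\item[(S2)] for some $a$, we have $\De_\pi^a\ker\phi_\pi=0$ and
$\De_\pi^aN_\pi\subseteq\phi_\pi(N_B)\subseteq\De_\pi^{-a}N_\pi$.
\end{itemize}
It is a \emph{system} if all the $\phi_\pi$ commute with $\fa$. Two presystems are
\emph{equivalent} if, for each $B$, their modules are isomorphic as graded
representations of $S_B$.
\end{definition}

Choosing one set $B$ of each type $\bd\ne0$, we define
\[
Z(N)=1+\sum_{\bd\ne0}X^\bd\,\ch\big(N_B^{S_B}\big).
\]
This series depends only on the equivalence class of $N$.

Suppose that $B$-modules $Q_B$ are given, functorially in $B$, each annihilated
by a power of $J_B$. The \emph{free system} on $Q$ is
\[
N_B=\bigoplus_{\si}Q_\si ,\qquad\text{so that}\qquad N_\pi=\bigoplus_{\si\le\pi}Q_\si ,
\]
with $\phi_\pi$ the projection. Condition (S2) holds because a power of $\De_\pi$
annihilates $Q_\si$ whenever $\si\not\le\pi$. The sum of the spaces $N_B^{S_B}$,
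together with $\C$ in type $0$, is the symmetric superalgebra on the sum of the
spaces $Q_B^{S_B}$. So Lemma~\ref{lem:weyl}(a) gives, for a free system,
\begin{equation}\label{eq:free}
(q-1)(1-t)\Log Z(N)=\sum_{\bd\ne0}X^\bd\;t\ch\big(\bar Q_B^{\,S_B}\big).
\end{equation}
The right side has exactly the signs claimed in Theorem~\ref{thm:main}. We will
prove the following result in Section 3.

\begin{theorem}\label{thm:free}
Every system is equivalent to a free system.
\end{theorem}

\subsection{A bundle on each edge}

Let $\Hilb_d$ be the Hilbert scheme of ideals $I\subset\C[x,y]$ of colength $d$.
It is smooth of dimension $2d$, and it carries a bundle of algebras with fibre
$\C[x,y]/I$. For $B$ of type $\bd$, put $\cH_B=\prod_i\Hilb_{d_i}$, and let
$\cA_i$ be the bundle of algebras on the $i$th factor. Let
$\cX_B\subset\cH_B\times(\C^2)^B$ be the reduced subscheme on which the points of
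colour $i$ are the zeros of the $i$th ideal, with multiplicity. It is projective
over $(\C^2)^B$. The affine group of $\C^2$ acts on all of these objects. We use
the following facts from \cite{Haiman} (Theorem 3.1 and Lemma 3.3.1 there, for the
first two) and \cite{NY}.
\begin{itemize}
\item[(H1)] The projection $\rho:\cX_B\to\cH_B$ is finite and flat, and
$(\rho_*\cO)^{S_B}=\cO$.
\item[(H2)] Over the open set where points in different blocks of $\pi$ are
distinct, splitting the ideals identifies $\cX_B$ with $\prod_{C\in\pi}\cX_C$.
There $\cA_i=\bigoplus_C\cA_{i,C}$.
\item[(H3)] The diagonal torus fixes the monomial ideals. At the one indexed by
$\la$, the algebra has character $A_\la=\sum_{(i,j)\in\la}q^{j-1}t^{i-1}$, and the
cotangent space has weights $q^{a_\la(s)+1}t^{-l_\la(s)}$ and
$q^{-a_\la(s)}t^{l_\la(s)+1}$, for $s\in\la$.
\end{itemize}
We use the same names for bundles on $\cH_B$ and for their pullbacks to $\cX_B$.

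Let $V$ be the span of $x$ and $y$, on which the affine group acts through its
linear part. For an edge $e:i\to j$, put $\cM=\Hom(\cA_i,\cA_j)$, and for $w\in V$
let $\ad_w\ga=w\ga-\ga w$ on $\cM$. Consider the equivariant complex
\begin{equation}\label{eq:monad}
\cM\xrightarrow{\ d_0\ }\Hom(V,\cM)\oplus\cA_j\oplus(\cA_i^*\otimes\det V^*)
\xrightarrow{\ d_1\ }\cM\otimes\det V^*,
\end{equation}
\[
d_0\ga=(\ad_x\ga,\ \ad_y\ga,\ \ga(1),\ 0),\qquad
d_1(\ga_x,\ga_y,v,\ell)=\ad_x\ga_y-\ad_y\ga_x+\ell(\cdot)1 .
\]
A map of $\C[x,y]$-modules between two of our algebras is zero if it kills $1$.
Hence $d_0$, and the transpose of $d_1$, are injective on every fibre. So
\[
\cE_e=(\ker d_1/\operatorname{im}d_0)\otimes\det V
\]
is a vector bundle. At a fixed point with $\la^i=\la$ and $\la^j=\mu$, its
character is
\begin{equation}\label{eq:char}
qtA_\mu+A_\la^*-(1-q)(1-t)A_\la^*A_\mu
=\sum_{s\in\la}q^{a_\mu(s)+1}t^{-l_\la(s)}+\sum_{s\in\mu}q^{-a_\la(s)}t^{l_\mu(s)+1},
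\end{equation}
where the star inverts $q$ and $t$. The equality is the computation of
\cite[Theorem 2.11]{NY}. Define
\[
\cF_B=\bigotimes_{i=1}^r(\det\cA_i)^{\otimes k_i}\otimes
\bigotimes_{e:\,\eps_e=1}\Lambda\,\cE_e\otimes\bigotimes_{e:\,\eps_e=-1}\Sym\cE_e .
\]
This is graded by $\bm\in\N^E$, with pieces $\cF_B^\bm$ of finite rank. We give
$\det\cA_i$ the parity $d_i$, and we declare $\cE_e$ odd exactly when $\eps_e=1$.
By \eqref{eq:char}, the signed character of $\cF_B$ at a fixed point is the
corresponding term of \eqref{eq:Z}, without its factors
$X_i^{|\la^i|}/n_{\la^i\la^i}(1)$.

For $g\in\C[x,y]$ we define two $\cO$-linear operators on $\cF_B$, acting on the
factor of the edge $e$:
\begin{itemize}
\item $\alpha_e(g)$ is multiplication by the section $(0,0,g,0)$ of $\cE_e$;
\item $\beta_e(g)$ is contraction with the linear form
$(\ga_x,\ga_y,v,\ell)\mapsto\ell(g)$.
\end{itemize}
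All these operators commute up to sign, since the sections in the first item have
$\ell=0$. Also $[\xi,\beta_e(g)]=\beta_e(\xi g)$ for $\xi\in\fa$. We extend
$\beta_e$ linearly to $g\in R_B[x,y]$. On the external product
$\cF_\pi=\boxtimes_{C\in\pi}\cF_C$, a superscript $C$ means that an operator acts
on the factor $\cF_C$.

\begin{lemma}\label{lem:split}
Over the open set $\De_\pi\ne0$ there are graded isomorphisms
$\Phi_\pi:\cF_B\to\cF_\pi$, functorial in bijections and transitive under
refinement, with the following properties.
\begin{itemize}
\item[\emph{(a)}] $\Phi_\pi\beta_e(g)=\sum_C\beta_e^C(g)\Phi_\pi$. Moreover, for
each block $C$ there is $h_C\in R_B[x]$ such that
$\Phi_\pi\beta_e(h_Cg)=\De_\pi\beta_e^C(g)\Phi_\pi$ for all $e$ and $g$.
\item[\emph{(b)}] For $\xi\in\fa$ we have $\xi\Phi_\pi-\Phi_\pi\xi=A_\xi\Phi_\pi$,
where $A_\xi$ is a linear combination of operators $\alpha_e^C(g)\beta_e^D(g')$
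with coefficients in $R_B[\De_\pi^{-1}]$.
\end{itemize}
\end{lemma}

\begin{proof}
By (H2) the determinants factorize canonically and equivariantly. So it is enough
to split each $\cE_e$ as a direct sum over the blocks. Write
$\cM=\bigoplus_{C,D}\cM_{CD}$, with $\cM_{CD}=\Hom(\cA_{i,D},\cA_{j,C})$. By the
Cayley--Hamilton theorem, $\chi_C(x)=\prod_{b\in C}(x-x_b)$ vanishes in every
$\cA_{i,C}$. For $C\ne D$, the element $z-z'$ is a unit of
$R_B[\De_\pi^{-1}][z,z']/(\chi_C(z),\chi_D(z'))$. Hence $\ad_x$ is invertible on
$\cM_{CD}$, and its inverse is a polynomial over $R_B[\De_\pi^{-1}]$ in left and
right multiplication by $x$.

Map the complex \eqref{eq:monad} for $B$ to the sum of the complexes for the
blocks, as follows. On the two outer terms, take the diagonal blocks. On the
middle term, use
\begin{equation}\label{eq:Phi}
(\ga_x,\ga_y,v,\ell)\ \longmapsto\
\Big((\ga_x)_{CC},\ (\ga_y)_{CC},\
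v_C-\sum_{D\ne C}\big(\ad_x^{-1}(\ga_x)_{CD}\big)(1_D),\ \ell_C\Big)_{C\in\pi}.
\end{equation}
Substitution shows that this commutes with $d_0$ and $d_1$. It is surjective. Its
kernel is the Koszul complex of $\ad_x,\ad_y$ on $\bigoplus_{C\ne D}\cM_{CD}$,
which is exact because $\ad_x$ is invertible. So it induces an isomorphism
$\cE_e\to\bigoplus_C\cE_{e,C}$. Functoriality and transitivity can be read off
from \eqref{eq:Phi}. These isomorphisms define $\Phi_\pi$.

The map \eqref{eq:Phi} preserves $\ell$, which gives the first claim in (a). The
resultant of $\chi_C$ and $\prod_{D\ne C}\chi_D$ divides $\De_\pi$. So there is
$h_C$ congruent to $\De_\pi$ modulo $\chi_C$, and to $0$ modulo every other
$\chi_D$. This gives the second claim.

For (b), note that \eqref{eq:Phi} depends on the coordinates only through the
expression $\ad_w^{-1}\ga_w$ with $w=x$. An affine transformation replaces $w$ by
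its image in $V$, and rescaling $w$ changes nothing. So $\Phi_\pi$ is graded and
commutes with $\partial_x$, $\partial_y$, $x\partial_y$ and $\eta$. Its commutator
with $\theta$ is, up to sign, its derivative along $w=x+sy$. On $\ker d_1$, and
in the block $CD$, we have
\[
\frac{d}{ds}\Big|_{s=0}(\ad_x+s\ad_y)^{-1}(\ga_x+s\ga_y)
=\ad_x^{-2}(\ad_x\ga_y-\ad_y\ga_x)=-\ad_x^{-2}\big(\ell_D(\cdot)1_C\big).
\]
Evaluating at $1_D$ gives $\sum_{a,a'}c_{aa'}\,\ell_D(x^{a'})\,x^{a}$, with
$c_{aa'}\in R_B[\De_\pi^{-1}]$, by the form of $\ad_x^{-1}$ found above. This
changes only the component $v_C$. The derivation that it induces on $\cF_\pi$ is
$\sum c_{aa'}\,\alpha^C_e(x^{a})\beta^D_e(x^{a'})$, and (b) follows.
\end{proof}

\begin{example}
Take one edge $1\to2$, and one point of each colour. Put $x_0=x_2-x_1$ and
$y_0=y_2-y_1$. We may normalize $v=0$, so $\cE_e$ is free with coordinates
$\ga_x,\ga_y$. The map \eqref{eq:Phi} sends these to
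$(v,\ell)=(-\ga_x/x_0,\ y_0\ga_x-x_0\ga_y)$. The coordinate $\ell$ is invariant
under $\theta$, but $v$ is not. Thus the error term in (b) really occurs.
\end{example}

\subsection{A presystem for the hook sum}

For a coloured set $B$ with $n$ elements, we define
\[
N_B=H^n_{\by=0}(\cX_B,\cF_B),
\]
the local cohomology with support in the locus where all the $y_b$ vanish. The
Lie algebra $\fa$ acts on the sheaf $\cF_B$ by differential operators. It
therefore acts on $N_B$, although it does not preserve the support. The operators
$\alpha_e(g)$ and $\beta_e(g)$ also act on $N_B$. We count the cohomological
degree $n$ in the parity, so that $N_B^\bm$ has parity $\pr(\bd,\bm)$.

\begin{proposition}\label{prop:pre}
The modules $N_B$, with the maps induced by $\Phi_\pi$, form a presystem, and
$Z(N)=Z$. Each $\ch N_B^\bm$ is $u^\bm$ times a symmetric Laurent polynomial in
$q,t$, divided by $((1-q)(1-t))^n$.
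\end{proposition}

\begin{proof}
Let $Y\subset\cH_B$ be the locus where all ideals are supported on the line
$y=0$. For a torus-equivariant vector bundle $\cG$ on $\cH_B$, we first show that
$H^k_Y(\cH_B,\cG)=0$ for $k\ne n$, and that $H^n_Y(\cH_B,\cG)$ has character
\begin{equation}\label{eq:cells}
(-1)^n\sum_{\la^1,\dots,\la^r}
\frac{\text{character of }\cG\text{ at }(\la^1,\dots,\la^r)}{\prod_in_{\la^i\la^i}(1)} .
\end{equation}
Consider the action $(x,y)\mapsto(sx,s^{-1}y)$. Since the Hilbert--Chow map is
proper, $Y$ is the set of points that have a limit as $s\to0$. By the theorem of
Bia\l ynicki-Birula \cite{BB}, $Y$ has a filtration by closed sets whose
successive differences are the attracting cells of the fixed points. By (H3),
each cell $S$ is an affine space of dimension $n$. Its coordinates have weights
$q^{a+1}t^{-l}$, and its conormal weights are $q^{-a}t^{l+1}$, where $a,l$ run
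over the arms and legs of the diagrams $\la^i$.

The cell $S$ is smooth, affine and of codimension $n$, so local cohomology along
it is concentrated in degree $n$. The order of pole filters this cohomology, with
quotients $\Gamma(S,\cG\otimes\det\nu\otimes\Sym^k\nu)$ for $k\ge0$, where $\nu$
is the normal bundle. An equivariant bundle on $S$ is free. So its character is
the character of the fibre of $\cG$ times
\[
\prod\frac1{1-q^{a+1}t^{-l}}\cdot\frac{q^{a}t^{-l-1}}{1-q^{a}t^{-l-1}} ,
\]
which is the term of \eqref{eq:cells}. The long exact sequences for the
filtration of $Y$ now prove the claim.

By (H1) we may take $\cG=\rho_*\cO\otimes\cF^\bm_B$. This shows that $\cF_B$ has
no local cohomology along $\by=0$ outside degree $n$. Taking $\cG=\cF_B^\bm$
computes the invariants of $S_B$, and gives $Z(N)=Z$.

Next, let $K_B=R\Gamma(\cX_B,\cF_B^\bm)$. Since $\cX_B$ is projective over
$(\C^2)^B$, this is represented by a finite complex of finitely generated
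bigraded free $R_B$-modules. The module $N_B^\bm$ is the only cohomology of its
tensor product with
\[
H^n_{(\by)}(R_B)=\C[x_b:b\in B]\otimes\Big(\prod_by_b^{-1}\Big)\C[y_b^{-1}:b\in B].
\]
This proves Definition~\ref{def:module}(b). It also shows that, as a rational
function, the character of $N_B^\bm$ is plus or minus the Euler characteristic of
$K_B$. The latter has the stated denominator, and it is symmetric because we can
exchange $x$ and $y$.

By the K\"unneth formula, the local cohomology of $\cF_\pi$ on $\prod_C\cX_C$ is
$N_\pi$, with the sign rule for the parities that we have chosen. Local
cohomology commutes with inverting $\De_\pi$. So $\Phi_\pi$ induces a map
$\phi_\pi$, and (S1) follows from transitivity.

It remains to prove (S2). Put $\De=\De_\pi$ and
$K_\pi=R\Gamma(\prod_C\cX_C,\cF_\pi^\bm)$. For finite free complexes, morphisms
in the derived category commute with localization. So for large $a$ there are
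morphisms $K_B\to K_\pi$ and $K_\pi\to K_B$ that localize to $\De^a\Phi_\pi$ and
$\De^a\Phi_\pi^{-1}$, and whose two composites are $\De^{2a}$. They induce maps
$\omega:N^\bm_B\to N^\bm_\pi$ and $\omega':N^\bm_\pi\to N^\bm_B$ with
\[
\omega=\De^a\phi_\pi,\qquad\omega'\omega=\De^{2a},\qquad\phi_\pi\omega'=\De^a .
\]
These three identities give the three parts of (S2).
\end{proof}

\section{Filtering the modules and a proof of the main result}

We now pass from the presystem of Proposition~\ref{prop:pre} to a system, and
from any system to a free one. Both steps take associated graded modules.

\subsection{Compatible filtrations}

A \emph{filtration} of a presystem is an increasing chain of $B$-submodules
$W_iN_B$, $i\in\Z$, for each $B$. It must be functorial in bijections, and in
each degree $\bm$ it must go from $0$ to $N_B^\bm$ in finitely many steps. We give
$N_\pi$ the tensor product filtration.

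\begin{definition}
A filtration is \emph{compatible} if, for all $B$, $\pi$ and $i$:
\begin{itemize}
\item[(F1)] $\phi_\pi(W_iN_B)\subseteq W_iN_\pi[\De_\pi^{-1}]$;
\item[(F2)] there is $c$ such that $\phi_\pi(s)\in W_iN_\pi[\De_\pi^{-1}]$
implies $\De_\pi^cs\in W_iN_B$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:gr}
For a compatible filtration, the modules $\gr N_B$ and the maps $\gr\phi_\pi$
form a presystem equivalent to $N$. It is a system if each
$\xi\phi_\pi-\phi_\pi\xi$, $\xi\in\fa$, maps $W_i$ into $W_{i-1}$ for all $i$.
\end{lemma}

\begin{proof}
The functor $\gr$ commutes with tensor products and localization, and
representations of $S_B$ are semisimple. So only (S2) needs proof. Write
$\De=\De_\pi$ and $\phi=\phi_\pi$, and take $a$ from (S2) and $c$ from (F2). The
kernel of $\gr\phi$ is annihilated by $\De^c$, by (F2) for $i-1$. If
$s'\in W_iN_\pi$, then $\De^as'=\phi(s)$ for some $s$, and $\De^cs\in W_iN_B$.
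Hence $\De^{a+c}\gr N_\pi$ lies in the image of $\gr\phi$. Finally, if
$s\in W_iN_B$, then $\De^a\phi(s)$ lies in $N_\pi\cap W_iN_\pi[\De^{-1}]$. This
intersection is $W_iN_\pi$, since $\De$ is injective on $N_\pi/W_iN_\pi$ by
Lemma~\ref{lem:weyl}(b).
\end{proof}

For a given $B$, this proof involves only $B$ and its subsets. This lets us build
compatible filtrations one size at a time.

\begin{lemma}\label{lem:extend}
Let $N$ be a system and $n\ge1$. Suppose that a compatible filtration is given on
the sets $B$ with $|B|\le n$, and that
\begin{equation}\label{eq:range}
W_iN_B=0\ \text{ for }i<-|B|,\qquad W_iN_B=N_B\ \text{ for }i\ge|B| .
\end{equation}
Then it extends to a compatible filtration on all sets.
\end{lemma}

\begin{proof}
Let $|B|>n$, and suppose that all smaller sets have been treated, with
\eqref{eq:range}. Put $W_iN_B=0$ for $i<-|B|$, and otherwise
\[
W_iN_B=\bigcap_{\si\ne\hat1}\phi_\si^{-1}\big(W_iN_\si[\De_\si^{-1}]\big).
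\]
These are $B$-submodules, because the $\phi_\si$ commute with $\fa$. Conditions
\eqref{eq:range} and (F1) are clear. For $i<-|B|$, (F2) follows from (S2).

Now let $i\ge-|B|$ and $\pi\ne\hat1$, and suppose that
$\phi_\pi(s)\in W_iN_\pi[\De_\pi^{-1}]$. Fix $\si\ne\hat1$, and let $\tau$ be the
coarsest common refinement of $\si$ and $\pi$. By (S1), and by (F1) for the blocks
of $\pi$,
\begin{equation}\label{eq:overlap}
\phi^\si_\tau(\phi_\si(s))=\phi^\pi_\tau(\phi_\pi(s))\in W_iN_\tau[\De_\tau^{-1}].
\end{equation}
The map $\gr\phi^\si_\tau$ is a localization of
$\bigotimes_{C\in\si}\gr\phi_{\pi|C}$. The kernel of a tensor product of linear
maps is spanned by the tensors that have one factor in a kernel. By
Lemma~\ref{lem:gr} for the blocks of $\si$, the kernel of $\gr\phi_{\pi|C}$ is
annihilated by a power of $\De_{\pi|C}$, and $\De_{\pi|C}$ divides $\De_\pi$. So
some $\De_\pi^c$ annihilates the kernel of $\gr\phi^\si_\tau$.

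If $\phi_\si(s)$ lies in $W_j$ with $j>i$, then its class in $\gr_j$ lies in this
kernel, by \eqref{eq:overlap}. Hence $\De_\pi^c\phi_\si(s)$ lies in $W_{j-1}$.
After at most $2|B|$ such steps we reach $W_i$. There are finitely many $\si$, so
(F2) follows.
\end{proof}

\subsection{Restoring the symmetry}

The presystem of Proposition~\ref{prop:pre} fails to be a system because of the
error term in Lemma~\ref{lem:split}(b). Every term of that error contains a
contraction, and this suggests a filtration.

\begin{proposition}\label{prop:system}
The presystem of Proposition~\ref{prop:pre} is equivalent to a system.
\end{proposition}

\begin{proof}
Put $W_iN_B=0$ for $i<0$. For $i\ge0$, let $W_iN_B$ be the set of elements that
are killed by every product of $i+1$ operators $\beta_e(g)$. It is a graded
$R_B$-submodule, and it is stable under $\fa$ because
$[\xi,\beta_e(g)]=\beta_e(\xi g)$. It contains $N_B^\bm$ once $i\ge\sum m_e$. Each
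$\beta_e(g)$ maps $W_i$ into $W_{i-1}$. Each $\alpha_e(g)$ preserves $W_i$, since
it commutes with the contractions up to sign.

We claim that $W_iN_\pi$ is the joint kernel of all products of $i+1$ operators
$\beta^C_e(g)$, $C\in\pi$. One inclusion is clear. For the other, take $s$ with a
nonzero class in $\gr_jN_\pi$. This class has a nonzero component in some
$\bigotimes_C\gr_{j_C}N_C$ with $\sum j_C=j$. Consider the products that have
exactly $j_C$ contractions on the factor $N_C$, for each $C$. They kill
$W_{j-1}N_\pi$ and all the other components. They are jointly injective on the
chosen component, since on each factor they are jointly injective on
$\gr_{j_C}N_C$. So some product of $j$ contractions does not kill $s$, and the
claim follows. It remains true after inverting $\De=\De_\pi$, because $\De$ is
injective on $N_\pi$.

Let $s\in W_iN_B$. By the second formula in Lemma~\ref{lem:split}(a),
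\[
\De^{i+1}\beta^{C_0}_{e_0}(g_0)\cdots\beta^{C_i}_{e_i}(g_i)\,\phi_\pi(s)
=\phi_\pi\big(\beta_{e_0}(h_{C_0}g_0)\cdots\beta_{e_i}(h_{C_i}g_i)\,s\big)=0 .
\]
This proves (F1). Conversely, let $\phi_\pi(s)\in W_iN_\pi[\De^{-1}]$. By the
first formula, any product of $i+1$ contractions sends $s$ into $\ker\phi_\pi$.
Take $a$ such that (S2) holds in all degrees at most that of $s$. Then
$\De^as\in W_iN_B$, which proves (F2).

Finally, each $\alpha^C_e(g)\beta^D_e(g')$ maps $W_iN_\pi$ into $W_{i-1}N_\pi$.
By Lemma~\ref{lem:split}(b) and Lemma~\ref{lem:gr}, $\gr N$ is a system.
\end{proof}

\subsection{Reduction to a free system}

Call a system \emph{free below $n$} if its restriction to the sets with fewer
than $n$ elements is isomorphic to the restriction of a free system.

\begin{lemma}\label{lem:step}
Let $N$ be a system that is free below $n$, where $n\ge2$. Then $N$ is equivalent
to a system that is free below $n+1$ and agrees with $N$ on the sets with fewer
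than $n$ elements.
\end{lemma}

\begin{proof}
Let $|B|=n$, and write $J=J_B$. The modules $Q_C$ are given for $|C|<n$, so
$Q_\si$ is defined for every $\si\ne\hat1$. Put
\[
P=\bigoplus_{\si\ne\hat1}Q_\si\ \subseteq\ \hat P=\bigoplus_{\si\ne\hat1}Q_\si[\De_\si^{-1}].
\]
Let $\psi_\si$ be $\phi_\si$ followed by the projection onto the summand
$Q_\si[\De_\si^{-1}]$, and let $\psi=(\psi_\si):N_B\to\hat P$. This map is
$R_B$-linear and commutes with $\fa$. For $\pi\ne\hat1$ we regard
$N_\pi[\De_\pi^{-1}]=\bigoplus_{\si\le\pi}Q_\si[\De_\pi^{-1}]$ as a submodule of
$\hat P$, by Lemma~\ref{lem:weyl}(b). Then (S1) says that
\begin{equation}\label{eq:psi}
\phi_\pi(s)=(\psi_\si(s))_{\si\le\pi}.
\end{equation}

We first show that, for some $k$,
\begin{equation}\label{eq:bounded}
J^k\ker\psi=0,\qquad J^k\psi(N_B)\subseteq P,\qquad J^kP\subseteq\psi(N_B).
\end{equation}
Fix $\pi\ne\hat1$. Some power $\De_\pi^c$ annihilates all the summands of
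$\hat P$ with $\si\not\le\pi$. On the other summands, $\psi$ agrees with
$\phi_\pi$ by \eqref{eq:psi}. So (S2) shows that the three statements hold with
$\De_\pi^{a+c}$ in place of $J^k$. The polynomials $\De_\pi$, $\pi\ne\hat1$, have
a common zero only where all the $x_b$ are equal. By the Nullstellensatz, the
ideal generated by the $\De_\pi^{a+c}$ contains a power of $J$. This proves
\eqref{eq:bounded}.

The key point is that the third statement improves to
\begin{equation}\label{eq:key}
P\subseteq\psi(N_B).
\end{equation}
To see this, fix a degree $\bm$ and consider $P'=P/(P\cap\psi(N_B))$ in that
degree. The field $\theta$ acts on $P'$. If $g\in R_B$ annihilates $P'$, then so
does $[\theta,g]=\theta(g)$. Let $\si\ne\hat1$, and choose two blocks $C,D$ of
$\si$. Since $\bar x_C-\bar x_D\in J$, its $k$th power annihilates $P'$. Hence so
does
\[
\theta^k\big((\bar x_C-\bar x_D)^k\big)=k!\,(\bar y_C-\bar y_D)^k .
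\]
But $\bar y_C-\bar y_D$ is surjective on $Q_\si$, by Lemma~\ref{lem:weyl}(b). So
$Q_\si$ has zero image in $P'$, and \eqref{eq:key} follows.

Now filter the modules on sets with fewer than $n$ elements trivially, with
$W_{-1}=0$ and $W_0$ the whole module. For $|B|=n$ put
\[
W_{-2}N_B=0,\qquad W_{-1}N_B=\ker\psi,\qquad W_0N_B=\psi^{-1}(P),\qquad W_1N_B=N_B .
\]
Condition (F1) follows from \eqref{eq:psi}. Condition (F2) follows from (S2) when
$i<0$. When $i=0$ it follows from \eqref{eq:bounded}, because $\De_\pi\in J$ for
$\pi\ne\hat1$. Extend this filtration by Lemma~\ref{lem:extend}. By
Lemma~\ref{lem:gr}, $\gr N$ is a system equivalent to $N$, and it agrees with $N$
on the sets with fewer than $n$ elements.

For $|B|=n$, \eqref{eq:key} shows that $\psi$ identifies $\gr_0N_B$ with $P$. Thus
\[
\gr N_B=P\oplus Q_B,\qquad\text{where}\quad Q_B=\ker\psi\ \oplus\ N_B/\psi^{-1}(P).
\]
By \eqref{eq:bounded}, $J^k$ annihilates $Q_B$. For $\pi\ne\hat1$, the map
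$\gr\phi_\pi$ vanishes on $Q_B$, since $\gr N_\pi$ is concentrated in degree $0$.
On $P$ it is the projection onto $\bigoplus_{\si\le\pi}Q_\si$, by \eqref{eq:psi}.
So $\gr N$ is free below $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Every system is free below $2$, since $J_B=0$ when $|B|=1$. Apply
Lemma~\ref{lem:step} for $n=2,3,\dots$ in turn. Each $Q_B$ is defined at step
$|B|$ and is never changed afterwards. The free system on these modules is
equivalent to the original system.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be the presystem of Proposition~\ref{prop:pre}, so that $Z(N)=Z$. By
Proposition~\ref{prop:system} and Theorem~\ref{thm:free}, it is equivalent to the
free system on some modules $Q_B$. By \eqref{eq:free}, for $B$ of type $\bd$,
\begin{equation}\label{eq:final}
(-1)^{\pr(\bd,\bm)}L_{\bd,\bm}=\sum_{i,j}\dim\big(\bar Q_B^{\,S_B}\big)^\bm_{i,j}\ q^it^{j+1}
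\end{equation}
in $\Q((q))((t^{-1}))$.

We show that $\bar Q_B^\bm$ is finite dimensional. We have
$\ch N_B=\sum_\si\prod_{C\in\si}\ch Q_C$. By Proposition~\ref{prop:pre} and
induction on $|B|$, the coefficient of $u^\bm$ in $\ch Q_B$ is a symmetric Laurent
polynomial divided by a power of $(1-q)(1-t)$. By Lemma~\ref{lem:weyl}(a), the
same is true of the coefficient $F(q,t)$ of $u^\bm$ in $t\ch\bar Q_B$.

For fixed $j$, the module $\bigoplus_i(Q_B)^\bm_{i,j}$ is finitely generated over
$\C[x_b:b\in B]$, and it is annihilated by a power of $J_B$. So it is finitely
generated over $\C[\bar x_B]$, and $\bigoplus_i(\bar Q_B)^\bm_{i,j}$ is finite
dimensional. Thus the coefficient of each power of $t$ in $F$ is a Laurent
polynomial in $q$, and $F$ has no pole along $q=1$. By symmetry it has none along
$t=1$. Hence $F$ is a Laurent polynomial. All of $\bar Q_B^\bm$ has the same
parity, so there is no cancellation in $F$, and $\bar Q_B^\bm$ is finite
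dimensional.

By Lemma~\ref{lem:weyl}(a), $\mathfrak{sl}_2$ acts on $\bar Q_B^\bm$, and this
action commutes with $S_B$. It preserves the total degree $i+j$, and it has weight
$i-(j+1)$ in bidegree $(i,j)$. Decompose the invariants of $S_B$, in each total
degree, into irreducible representations. This writes \eqref{eq:final} as a finite
sum of terms $(qt)^a(q^b+q^{b-1}t+\dots+t^b)$, as required.
\end{proof}

\end{document}
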